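# Semiring Provenance for Parity Games: The Scope and the Cost of the Sum of Strategies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Sum-of-Strategies Theorem of Grädel, Lücking and Naaf identifies the semiring value of the winning formula of a Büchi game with the sum of the values of its absorption-dominant winning strategies. It assumes an absorptive, fully-continuous semiring. We replace both assumptions by two laws for the infinitary power, which are also necessary, and prove the theorem for all parity games, together with a closed form for the sum.

We then determine the cost of computing the sum. Over every semiring satisfying the two laws, parity games with $n$ positions require $n^{\Theta(\log n/\log\log n)}$ semiring operations in the worst case. In particular, this is the monotone circuit complexity of parity games. The upper bound lies below the barrier for universal trees, and the lower bound is unconditional.

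## 1. Introduction

The winning region of a Büchi or parity game is defined by a formula $\mathsf{win}_0(x)$ with alternating least and greatest fixed points. If the moves carry values from a semiring, the formula can be evaluated in that semiring. Grädel, Lücking and Naaf [GLN24] showed that for Büchi games the result is the sum of the values of those winning strategies that make no redundant moves. They derive this from a theorem of Dannert, Grädel, Naaf and Tannen [DGNT21] on model-checking games, and they point out that the same route is open for parity games. Both theorems require the semiring to be absorptive and fully continuous.

To evaluate the formula, one can use Naaf's closed forms for a single least or greatest fixed point [Naa21]. Applied recursively, they take $n^{O(d)}$ semiring operations for $n$ positions and $d$ priorities. In the Boolean semiring, the quasi-polynomial algorithms [CJKLS17, JL17] yield monotone circuits of size $n^{O(\log d)}$. They rest on universal trees, which have size $n^{\Omega(\log n)}$ when $d$ is unrestricted [CDFJLP19]. Recent preprints solve parity games in polynomial time by numerical methods (see [Com26], which builds on work of OpenAI). This makes it natural to ask whether polynomially many semiring operations suffice as well.

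We shall prove the following.

**Scope.** The Sum-of-Strategies Theorem needs neither absorption nor continuity. As long as the fixed points exist, it holds for all parity games exactly if it holds for Büchi games with at most three positions, and this amounts to two algebraic laws (Theorem 4.1). For absorptive semirings, axioms of this kind were proposed by Naaf [Naa21, Appendix B], following Cohen's $\omega$-algebras [Coh00]. Our proof uses his symbolic elimination method, which goes back to Hopkins and Kozen [HK99].

**Closed form.** The sum is obtained by evaluating a monotone Boolean function on the infinitary powers of the edge values, and then applying $n$ rounds of plain iteration. This extends Naaf's formula $F^n(F^n(\mathbf 1)^\infty)$ for one greatest fixed point to arbitrary alternation.

**Cost.** The sum can be computed with $n^{O(\log d/\log\log d)}$ operations. This is optimal, up to the constant in the exponent, whenever $d\ge 2^{(\log n)^\varepsilon}$ for a fixed $\varepsilon>0$ (Theorem 5.1). To our knowledge, both bounds are new even for the Boolean semiring.

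## 2. Parity Games and Strategies

We write $[d]=\{1,\dots,d\}$ and take logarithms to base 2. A *parity game* $\mathcal G=(V,V_0,V_1,E,\Omega)$ is a finite directed graph in which every position has a successor, with a partition $V=V_0\,\dot\cup\,V_1$ between the players and priorities $\Omega\colon V\to[d]$. We put $n=|V|$. Player 0 wins a play if the largest priority seen infinitely often is even. Büchi games are the case $d=2$. Parity games are positionally determined: the two winning regions partition $V$, and each player has one positional strategy that wins from their whole region [EJ91].

As in [GLN24], a *strategy* $\mathcal S$ of Player 0 from $v$ is the tree of finite plays from $v$ consistent with it. Its *edge profile* lists the number $\#_e(\mathcal S)\in\mathbb N\cup\{\infty\}$ of occurrences of each edge $e$ in this tree. A strategy *absorbs* another if its profile is pointwise smaller or equal. It is *absorption-dominant* if its profile is minimal among all strategies from $v$. By Dickson's lemma there are finitely many minimal profiles.

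Let $E_\infty(\mathcal S)$ be the set of edges occurring infinitely often in $\mathcal S$. Beyond some depth, $\mathcal S$ uses no other edges.

**Lemma 2.1.** *Every winning strategy is absorbed by an absorption-dominant winning strategy.*

*Proof* (cf. [GLN24, Section 3]). It suffices to show that a winning strategy $\mathcal S$ whose profile is minimal among winning strategies is absorption-dominant. From all positions at a sufficiently large depth of $\mathcal S$, Player 0 wins using only edges in $E_\infty(\mathcal S)$. One positional strategy does so from all of them. Switching to it at that depth gives a winning strategy that absorbs $\mathcal S$, and hence has the same profile.

So the positional strategy uses every edge of $E_\infty(\mathcal S)$, and every infinite path in $E_\infty(\mathcal S)$ is won by Player 0. Any strategy absorbing $\mathcal S$ is therefore winning, and has the same profile as $\mathcal S$. ∎

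For each position $v$ we define a monotone Boolean function $f_v\colon\{0,1\}^E\to\{0,1\}$. We put $f_v(\xi)=1$ if Player 0 has a winning strategy from $v$ whose tree contains only edges $e$ with $\xi_e=1$. Equivalently, she wins when all other edges are redirected to a losing sink. We identify subsets of $E$ with their characteristic vectors.

## 3. Semiring Semantics without Continuity

### 3.1. Semirings

All semirings $K$ are commutative, have $0\neq1$, and are *naturally ordered*: the relation $a\le b$, defined by $\exists c\,(a+c=b)$, is a partial order. A semiring is *absorptive* if $1+a=1$ for all $a$. It is *chain-complete* if every chain has a supremum and an infimum. It is *fully continuous* if, in addition, both operations preserve suprema and infima of non-empty chains.

**Definition 3.1.** A semiring is *admissible* if it has an operation $a\mapsto a^\infty$ such that, for all $a,b,c$,

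- **(P1)** $a\cdot a^\infty=a^\infty=a^\infty\cdot a^\infty$;
- **(P2)** $c\le ac+b\cdot1^\infty$ implies $c\le a^\infty+b\cdot1^\infty$.

Taking $b=0$ shows that $a^\infty$ is the greatest $c$ with $c\le ac$. So the operation is unique and monotone, and $\top:=1^\infty$ is the greatest element of $K$.

**Example 3.2.** Every fully-continuous semiring is admissible, with $a^\infty=\inf_j a^j\top$, where $\top$ is the greatest element. Law (P1) follows from continuity and $\top\top=\top$. The premise of (P2) gives $c\le a^j\top+b\top$ for all $j$ by induction, and we pass to the infimum. This covers the semirings of [GLN24], and also non-absorptive ones such as $\mathbb N^\infty$ and $\mathbb N^\infty[\![X]\!]$.

Admissible semirings need not be complete. Examples are all bounded distributive lattices, with $a^\infty=a$, and $([0,1]\cap\mathbb Q,\max,\cdot)$, with $a^\infty=0$ for $a<1$.

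**Lemma 3.3.** *If $K$ is admissible and absorptive, then $(a^\infty)^\infty=a^\infty\le a$. The map $a\mapsto a^\infty$ is a semiring homomorphism, and its image is a bounded distributive lattice.*

*Proof.* We have $1^\infty=1$ and $a^\infty=aa^\infty\le a$. From $a^\infty\le a^\infty a^\infty$ we get $a^\infty\le(a^\infty)^\infty$. Since $a^\infty b^\infty=ab\cdot a^\infty b^\infty$,
$$a^\infty b^\infty\le(ab)^\infty=(ab)^\infty(ab)^\infty\le a^\infty b^\infty .$$
For $c=(a+b)^\infty$ we have $c=ac+bc$. Two applications of (P2) give $c\le a^\infty+bc$ and then $c\le a^\infty+b^\infty$. The reverse inequality holds by monotonicity. Finally, an absorptive semiring with idempotent multiplication is a bounded distributive lattice. ∎

### 3.2. The Formula

By the least fixed point of a monotone map $g$ we mean the least $Y$ with $g(Y)\le Y$, and dually for the greatest fixed point. They are indeed fixed points, and over a chain-complete semiring they always exist.

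An edge-tracking interpretation amounts to a map $\pi\colon E\to K$. It induces the operator $F\colon K^V\to K^V$ with
$$F_v(Y)=\sum_{vw\in E}\pi(vw)\,Y_w\quad(v\in V_0),\qquad F_v(Y)=\prod_{vw\in E}\pi(vw)\,Y_w\quad(v\in V_1).$$
Put $\Phi_0(Y^1,\dots,Y^d)_v=F_v(Y^{\Omega(v)})$. Let $\Phi_j(Y^{j+1},\dots,Y^d)$ be the least fixed point of $Y^j\mapsto\Phi_{j-1}(Y^j,\dots,Y^d)$ if $j$ is odd, and the greatest if $j$ is even. If all these fixed points exist, we say that the semantics is *defined* and put
$$\pi[\![\mathsf{win}_0(v)]\!]=(\Phi_d)_v .$$
For $d=2$ this is the valuation studied in [GLN24]. In the Boolean semiring $\mathbb B$ it equals $f_v(\pi)$, by the classical fixed-point description of winning regions [EJ91, Wal02].

The value of a strategy is $\pi[\![\mathcal S]\!]=\prod_{e\in E}\pi(e)^{\#_e(\mathcal S)}$. Sums over strategies have one summand for each edge profile.

## 4. The Sum-of-Strategies Theorem

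For admissible $K$, define $U\in K^V$ by
$$U_v=\sum_{D\subseteq E,\ f_v(D)=1}\ \prod_{e\in D}\pi(e)^\infty .$$

**Theorem 4.1 (Sum of Strategies).** *Let $\mathcal G$ be a parity game, $K$ an admissible semiring and $\pi\colon E\to K$. The semantics is defined if $K$ is absorptive or chain-complete. Whenever it is defined,*
$$\pi[\![\mathsf{win}_0(v)]\!]=\sum\big\{\pi[\![\mathcal S]\!]\ \big|\ \mathcal S\text{ is winning and absorption-dominant from }v\big\}=F^n(U)_v .$$
*Conversely, let $K$ be any semiring with a unary operation $^\infty$. If the first equality holds for all Büchi games with at most three positions, then the operation satisfies (P1) and (P2).*

**Example 4.2.** Consider two positions $v,w$ of Player 0, both of priority 2. Let $v$ have a loop of value $a$ and an edge of value $b$ to $w$, and let $w$ have a loop of value 1. The sum of strategies from $v$ is $a^\infty+b\cdot 1^\infty$.

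The ideals of $\mathbb Z$ form an absorptive semiring and a complete lattice. For $a=(2)$ and $b=(3)$ the formula has value $(1)$, since $(2)+(3)=(1)$. But $a^\infty=(0)$, so the sum is $(3)$. Thus absorption and completeness alone do not suffice.

### 4.1. Proof for Absorptive Semirings

Let $K$ be admissible and absorptive. A *term* is built from $0$, $1$, the values $\pi(e)$ and variables by $+$, $\cdot$ and $^\infty$.

**Elimination.** By Lemma 3.3, every term can be written, as a function of one variable $x$, in the form $g(x)=b+\sum_i c_ix^{n_i}$ with $1\le n_i\le\infty$. For $c=\sum_ic_i$ we have $b\le g(x)\le b+cx$ and $g(c^\infty)=b+c^\infty$. Together with (P2), this gives
$$\operatorname{lfp}g=g(0),\qquad \operatorname{gfp}g=b+c^\infty=g(0)+g(1)^\infty. \tag{1}$$
Both are terms in the remaining variables.

Consider a system of term equations $x_i=g_i(x_1,\dots,x_N)$, each marked "least" or "greatest". Solve the first equation by (1), substitute the result into the others, solve those recursively, and substitute back. We call the result the *solution* of the system.

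By Bekić's principle, eliminating a block of equations with the same mark computes their simultaneous least or greatest fixed point. With our definition of these fixed points, the principle holds in any partial order. We apply it to the system
$$Y^1_v=F_v(Y^{\Omega(v)}),\qquad Y^j_v=Y^{j-1}_v\quad(2\le j\le d), \tag{2}$$
in which block $j$ is marked according to the parity of $j$. Eliminating block $j$ yields $\Phi_j$. Hence the semantics is defined, and the solution of (2) is $(W,\dots,W)$, where $W=\Phi_d=F(W)$. Each $W_v$ is given by a term that does not depend on $K$.

**Lemma 4.3.** *Let $s$ be the solution of a system $x=g(x)$. If $s^\infty\le z\le s$ and $g(z)\le z$, then $z=s$.*

*Proof.* We use induction on the number of equations. Write $s=(s_1,s')$ and $z=(z_1,z')$, and let $t$ be the term that (1) gives for $x_1$, so that $s_1=t(s')$.

We claim that $t(z')\le z_1$. First, $g_1(0,z')\le g_1(z)\le z_1$. If the equation is marked "greatest", then also $g_1(1,z')^\infty\le t(s')=s_1$, and applying $^\infty$ gives $g_1(1,z')^\infty\le s_1^\infty\le z_1$.

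By the claim, $z'$ satisfies the hypotheses for the reduced system. So $z'=s'$, and $s_1=t(z')\le z_1$. ∎

**The closed form.** By Lemma 3.3, we obtain $W_v^\infty$ by deleting every $^\infty$ from the term for $W_v$ and evaluating the resulting lattice polynomial at the elements $\pi(e)^\infty$. Over $\mathbb B$ this polynomial computes $f_v$. Lattice polynomials that agree over $\mathbb B$ agree over every bounded distributive lattice, so $W^\infty=U$. It follows that
$$U=F(W)^\infty=F(U)^\infty\le F(U).$$

A *prefix* is a finite initial part of a strategy tree in which each node keeps all of its children or none. Its value is the product of $\pi(e)$ over all its edge occurrences and of $U_w$ over all its leaves, where $w$ is the position at the leaf. By distributivity, $F^j(U)_v$ is the sum of the values of the prefixes from $v$ with all leaves at depth $j$. Since $U\le F(U)$, it bounds the value of every prefix of height at most $j$.

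If a position repeats on a branch of a prefix, we may replace the subtree at the upper occurrence by the subtree at the lower one. This only removes factors, so the value does not decrease. Every prefix is thus dominated by one of height less than $n$, and $F^j(U)=F^n(U)$ for all $j\ge n$.

The vector $Z=F^n(U)$ now satisfies $F(Z)=Z$ and $W^\infty\le Z\le F^n(W)=W$. Lemma 4.3, applied to (2) and $(Z,\dots,Z)$, gives $W=F^n(U)$.

**The sum.** Expand the factors $U_w$ in $F^n(U)_v$. A summand then consists of a prefix and, for each leaf at a position $w$, a set $D$ with $f_w(D)=1$. Attach to each leaf a winning strategy within its set $D$. The result is a winning strategy whose value is at least the summand. By Lemma 2.1, $W_v$ is at most the sum in the theorem.

Conversely, let $\mathcal S$ be winning from $v$, and put $c=\prod_{e\in E_\infty(\mathcal S)}\pi(e)^\infty$. Cut $\mathcal S$ at a depth $j\ge n$ beyond which only edges from $E_\infty(\mathcal S)$ occur. If $a$ is the product of the edge values above the cut, then $\pi[\![\mathcal S]\!]=ac$. We have $c=c^2$, and $c\le U_w$ at every leaf. Hence $\pi[\![\mathcal S]\!]\le F^j(U)_v=W_v$. As addition is idempotent, the absorptive case follows.

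### 4.2. Removing Absorption

Let $K$ be admissible and suppose that the semantics is defined. The set $K'=\top K$ is an absorptive semiring with unit $\top$, ordered as in $K$. The map $a\mapsto\top a$ is a homomorphism onto $K'$, and $a\le\top a$.

Since $\top a^\infty$ solves $c=ac$, we have $\top a^\infty=a^\infty$. On $K'$ the inequalities $c\le ac$ and $c\le\top ac$ coincide, so $(\top a)^\infty=a^\infty$. In particular, $K'$ is admissible.

Put $\pi'=\top\pi$. Every strategy uses some edge infinitely often, so $\pi$ and $\pi'$ give the same strategy values. They also give the same vector $U$. Every position has a successor, so they induce the same operator on $(K')^V$. It remains to show, by induction on $j$, that $\Phi_j$ is the same in $K$ and $K'$ for arguments from $K'$.

Let $g$ be the operator on $K^V$ whose fixed point is taken at stage $j$. By induction, it restricts to the corresponding operator $g'$ on $(K')^V$.

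- If $Y\le g(Y)$, then $\top Y\le\top g(\top Y)=g'(\top Y)$. Hence $Y\le\top Y\le\operatorname{gfp}g'$, and so $\operatorname{gfp}g=\operatorname{gfp}g'$.
- Elimination by the first rule of (1) obtains $\operatorname{lfp}g'$ from $0$ by finitely many applications of the components of $g'$. So it lies below every $Y\in K^V$ with $g(Y)\le Y$, and $\operatorname{lfp}g=\operatorname{lfp}g'$.

### 4.3. Necessity of the Laws

We use games in which all priorities are 2, so that the value of the formula is $\operatorname{gfp}F$. A single position $w$ with a loop of value $a$ gives $a^\infty=a\cdot a^\infty$.

Now add a position of Player 1 that leads to $w$ both directly and through a third position, along edges of value 1. There the formula has value $a^\infty a^\infty$, while the only strategy has value $a^\infty$. This proves (P1).

In the game of Example 4.2, the premise of (P2) says that $(c,1^\infty)\le F(c,1^\infty)$. So $c$ is at most the value at $v$, which is $a^\infty+b\cdot1^\infty$. This completes the proof of Theorem 4.1. ∎

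## 5. Complexity

A *circuit over $K$* has inputs $\pi(e)$, constants $0$ and $1$, binary gates $+$ and $\cdot$, and unary gates $^\infty$. Its size is its number of nodes. Let $C_K(n,d)$ be the least number with the following property: for every game with at most $n$ positions and priorities in $[d]$, and every position $v$, some circuit of at most that size computes the sum of strategies from $v$ for all $\pi$. The circuit may depend on the game, and we do not count the time needed to construct it.

**Theorem 5.1.** *For every admissible semiring $K$,*
$$C_K(n,d)\le n^{O(\log d/\log\log d)}\quad\text{for }4\le d\le n,$$
$$C_K(n,d)\ge n^{\Omega(\log d/\log\log n)}\quad\text{for }(\log n)^{48}\le d\le n,$$
*with absolute implied constants. In particular, $C_K(n,n)=n^{\Theta(\log n/\log\log n)}$.*

The closed form reduces this to monotone Boolean circuits. The elements $\pi(e)^\infty$ lie in a distributive lattice inside $K$, so a monotone circuit for $f_w$, with its constants propagated away, computes $U_w$ from them. Doing this for all $w$ and spending $O(n|E|)$ further operations yields $F^n(U)$.

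Conversely, take a circuit over $K$ for the sum, give it inputs from $\{0,\top\}$, and multiply the value at each node by $\top$. This is a computation in $\{0,\top\}\cong\mathbb B$, where $^\infty$ is the identity. We obtain a monotone circuit for $f_v$ that is no larger.

### 5.1. The Upper Bound

We use the correspondence between monotone circuits and communication protocols with a potential, due to Karchmer and Wigderson [KW90] and Razborov [Raz95]. The main idea is to guess the outcomes of many comparisons at once, and to record a single score that increases when the guess is corrected.

Fix a non-constant $f=f_{v_0}$. Alice holds $\xi\in f^{-1}(1)$ and Bob holds $\zeta\in f^{-1}(0)$. They seek an edge $e$ with $\xi_e=1$ and $\zeta_e=0$.

**Progress measures.** Alice fixes a positional winning strategy within $\xi$. Let $H_0$ be the graph reachable from $v_0$ under it. Bob fixes a positional strategy of Player 1 under which every play from $v_0$ leaves $\zeta$ or is won by Player 1. Let $H_1$ be the graph reachable from $v_0$ under it along edges of $\zeta$. The largest priority on a cycle is even in $H_0$ and odd in $H_1$.

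We use progress measures as in [Jur00]. For $v\in H_0$ and odd $j$, let $-\alpha_j(v)$ be the largest number of positions of priority $j$ on a path in $H_0$ that starts at $v$ and has no priority above $j$. This number is finite, and we take it to be 0 if $\Omega(v)>j$. Put $\alpha_j(v)=0$ for even $j$. Define $\beta(v)$ in the same way from $H_1$, with the parities exchanged, and let $\gamma(v)=\alpha(v)+\beta(v)\in\mathbb Z^d$.

Order $\mathbb Z^d$ lexicographically, with coordinate $d$ most significant. Along an edge $vw$ of $H_0\cap H_1$, no coordinate above $\Omega(v)$ decreases, and coordinate $\Omega(v)$ increases. Hence $\gamma(v)<\gamma(w)$.

For $z\ne0$, let $\Delta(z)=j\cdot\operatorname{sgn}(z_j)$, where $j$ is the most significant non-zero coordinate. Let $\Delta(0)=0$. The map $\Delta$ is weakly increasing. Suppose that $a$ is supported on odd and $b$ on even coordinates. Then $\Delta(a+b)$ is whichever of $\Delta(a)$ and $\Delta(b)$ has the larger absolute value, so it has the sign of $\Delta(a)+\Delta(b)$.

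**Scores and cells.** Put $p=\lceil(\log d)^{1/3}\rceil\ge2$ and $N=(p+1)^2$. For a finite non-empty $X\subseteq\mathbb Z^d$, its *pivots*, numbered $0,\dots,p$, are its minimum and its elements of rank $\lceil i|X|/p\rceil$ for $i\in[p]$. An interval of $X$ without a pivot has at most $|X|/p$ elements.

Suppose Alice has a set $X$ of her vectors and Bob a set $Y$ of his. A *listing* is a bijection $\sigma\colon[N]\to\{0,\dots,p\}^2$. Let $a_h\in X$ and $b_h\in Y$ be the pivots numbered by $\sigma(h)$, and put $z_h=a_h+b_h$. The listing is *sorted* if $z_1\le\dots\le z_N$. Its *scores* are
$$s_0=\sum_{g<h}\Delta(a_h-a_g),\qquad s_1=\sum_{g<h}\Delta(b_h-b_g).$$
Each pair contributes to $s_0+s_1$ a number with the sign of $z_h-z_g$, and listing the pair in the other order negates this number. Hence $s_0+s_1$ is maximal exactly for the sorted listings.

For $h<N$ and $d\ge\ell\ge0\ge\ell'\ge-d$, the *cell* $(h,\ell,\ell')$ is
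$$\{z\in X+Y\mid\Delta(z-z_h)=\ell,\ \Delta(z-z_{h+1})=\ell'\}.$$
For odd $\ell$, the equation $\Delta(a+b-z_h)=\ell$ says that $\Delta(a-a_h)=\ell$ and $|\Delta(b-b_h)|<|\ell|$. The case of even $\ell\neq 0$ is symmetric, and $\ell=0$ means that both differences vanish. The same applies to $\ell'$. So the cell has the form $X'+Y'$, with intervals $X'\subseteq X$ and $Y'\subseteq Y$ that their owners can determine alone from $\sigma,h,\ell,\ell'$.

All sorted listings give the same sequence $(z_h)$, and their cells have the following properties.

1. They cover $X+Y$, because $z_1$ and $z_N$ are its extreme elements.
2. If $z<z'$, then the triple of any cell containing $z$ is lexicographically at most the triple of any cell containing $z'$. This holds because a cell lies between $z_h$ and $z_{h+1}$ and $\Delta$ is weakly increasing.
3. A non-empty cell is a singleton, or has $|X'|\le|X|/p$, or has $|Y'|\le|Y|/p$. Indeed, if $\ell,\ell'\neq0$, then the cell contains no sum of two pivots, so $X'$ or $Y'$ has no pivot.

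**States.** A *record* consists of a listing, two integers $s_0,s_1$ of absolute value at most $N^2d$, a triple $(h,\ell,\ell')$, and a flag naming one of the three alternatives in property 3. It is *valid* for $(X,Y)$ if $s_0,s_1$ are the scores of the listing and the cell satisfies the named alternative. The listing need not be sorted.

A *state* is a position $v$ together with a sequence of $r\ge0$ records, of which only the last may be flagged as a singleton. Put $X_0=\alpha(H_0)$ and $Y_0=\beta(H_1)$. The state is *valid* for $(\xi,\zeta)$ if

- for each $i\in[r]$, record $i$ is valid for $(X_{i-1},Y_{i-1})$, and we denote its cell by $X_i+Y_i$;
- $v\in H_0\cap H_1$ and $\gamma(v)\in X_r+Y_r$.

Validity is the conjunction of a condition on $\xi$ and a condition on $\zeta$, so it defines a rectangle of inputs. It forces $r\le2\log_pn+1$. Since $N!=d^{O(1)}$, there are $d^{O(1)}$ records. So at most $n^{O(\log d/\log\log d)}$ states are ever valid.

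The *key* of a state is its sequence of tuples $(s_0+s_1,h,\ell,\ell')$. We order keys lexicographically, with proper extensions counting as larger.

**Lemma 5.2.** *From a valid state, with $O(\log n+p^2\log d)$ bits of communication, Alice and Bob can find an edge as required or a valid state with a larger key.*

*Proof.* If $v\in V_0$, Alice names the successor $w$ chosen by her strategy, and otherwise Bob names his. In both cases $vw\in H_0$, so $\xi_{vw}=1$. If $\zeta_{vw}=0$, Bob says so and they are done. Otherwise $vw\in H_1$ and $\gamma(v)<\gamma(w)$.

They now find the largest $i\le r$ with $\alpha(w)\in X_i$ and $\beta(w)\in Y_i$. The sets are nested, so each sends one index. The set $X_i+Y_i$ contains both $\gamma(v)$ and $\gamma(w)$, so it is not a singleton.

Alice sends the values of $\Delta$ on all differences among $\alpha(w)$ and the pivots of $X_i$, and Bob does likewise. This determines a sorted listing for $(X_i,Y_i)$, its scores, and a cell containing $\gamma(w)$. With $O(1)$ more bits they find a flag. The new state consists of $w$, the first $i$ old records and this new record. It is valid.

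If $i=r$, the new key extends the old one. If $i<r$ and the old record $i+1$ has an unsorted listing, then $s_0+s_1$ has increased. If that listing is sorted, then $s_0+s_1$ is unchanged. In this case the old cell contains $\gamma(v)$ but not $\gamma(w)$, so the triple has increased by property 2. ∎

**The circuit.** For each state with a non-empty rectangle $A\times B$, we build a gate that accepts $A$ and rejects $B$, by descending induction on the key. Take the protocol tree of Lemma 5.2 on $A\times B$, without unreachable nodes. At each leaf, put the variable of the edge found or the gate of the new state. Replace Alice's nodes by $\lor$ and Bob's nodes by $\land$. By induction from the leaves, every node separates the two sides of the rectangle of inputs reaching it.

The state consisting of $v_0$ and no records is valid for all inputs, so its gate computes $f$. As $d\le n$, we have $p^2\log d=O(\log n\log d/\log\log d)$. This proves the upper bound of Theorem 5.1.

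### 5.2. A Family of Hard Games

Let $k$ be sufficiently large. From now on,
$$p=k^6,\qquad q=p^4,\qquad q\le m\le q^k .$$

**Proposition 5.3.** *There is a parity game with at most $q^{4k}$ positions and priorities in $[2km]$, with a position $v_0$, such that every monotone circuit for $f_{v_0}$ has size greater than $\frac12m^{k/100}$.*

This implies the lower bound of Theorem 5.1. Take the largest $k$ with $q^{4k}\le n$, so that $k=\Theta(\log n/\log\log n)$ and $q^k=n^{\Omega(1)}$. Since $q^2\le d\le n$, the number $m=\min(q^k,\lfloor d/(2k)\rfloor)$ satisfies $m\ge q$ and $m=d^{\Omega(1)}$.

**The game.** A *node* is a word in the tree $T=[p]^{\le k}$. The *targets* of a node $w$ are its children and its non-empty prefixes, including $w$ itself if it is not the root. There are at most $2p$ of them.

A *stack* is a node $w$ with a label from $[q]$ on each of its non-empty prefixes. The game starts at the empty stack $v_0$ and proceeds in rounds. From a stack with node $w$:

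1. Player 0 names some $\rho\in[q]^k$.
2. Player 1 names a target $u$ of $w$.
3. Player 0 names some $\theta\in[m]$. If $u$ is a child of $w$, she also names some $s\in[q]$. Otherwise $s$ is the label of $u$ on the stack.
4. Player 1 either moves to the *exit* $(w,\rho,u,s,\theta)$ or continues. If he continues and $u$ is a child, then $u$ is *pushed* with label $s$. If he continues and $u$ is a prefix, then $u$ is *popped*: the stack is cut back to the parent of $u$.

A push passes through a position of priority $2m(k-|u|)+2\theta-1$, and a pop through one of priority $2m(k-|u|)+2\theta$. Each exit has a single edge, leading to a sink with a loop and priority 2. All other priorities are 1. The number of positions is $O((pq)^k\cdot q^k\cdot pqm)\le q^{4k}$.

We fix the variables of all edges to 1, except for the edges leaving exits. Let $f$ be the resulting restriction of $f_{v_0}$, with one variable for each exit.

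**The inputs.** We introduce two kinds of *registers*.

- Every node $w$ has a *pointer* $P_w$. Its addresses are the elements of $[q]^k$, and its values are the targets of $w$.
- Every non-root node $u$ has a *switch* $Q_u$. Its addresses are the elements of $[q]$, and its values are 0 and 1.

An *address vector* $r$ chooses an address $r(g)$ for each register $g$. A *table* $b$ consists of a value $b(g,\rho)$ for each register $g$ and each address $\rho$ of $g$, and a number $y_u\in[m]$ for each non-root node $u$. We call these the *entries* of $b$. Finally, let $x$ assign a number $x_u\in[m]$ to each non-root node.

We define inputs $\xi^{r,x}$ and $\zeta^b$ by their values at the exit $(w,\rho,u,s,\theta)$.

- $\xi^{r,x}$ is 1 if, and only if, $\rho=r(P_w)$, $s=r(Q_u)$ and $\theta=x_u$.
- $\zeta^b$ is 0 if, and only if, $b(P_w,\rho)=u$ and exactly one of the following two statements holds: "$u$ is a child of $w$" and "$b(Q_u,s)=1$ and $y_u\le\theta$".

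**Lemma 5.4.** *We have $f(\xi^{r,x})=1$ and $f(\zeta^b)=0$ for all $r,x,b$.*

*Proof.* In a play that never exits, let $j$ be the least depth at which infinitely many pushes or pops occur. Eventually the pushes and pops of depth $j$ alternate, and each pop has the same $u$ and $s$ as the preceding push. These moves determine the winner.

For $\xi^{r,x}$, Player 0 always names $r(P_w)$, $x_u$ and, when required, $r(Q_u)$. Every exit reached has value 1. A push and its pop have the same $\theta$, so the even priority of the pop is larger.

For $\zeta^b$, Player 1 names $u=b(P_w,\rho)$ and exits exactly when the exit has value 0. A push then has $b(Q_u,s)=1$ and $\theta\ge y_u$, so its pop has some $\theta'<y_u\le\theta$. The odd priority of the push is larger. ∎

### 5.3. The Lower Bound

We follow the scheme of Razborov's approximation method [Raz85], as it is used for dag-like lifting by Garg, Göös, Kamath and Sokolov [GGKS20]. The partition into spread pieces comes from [GPW17], and the use of the spread lemma from Lovett, Meka, Mertz, Pitassi and Zhang [LMMPZ22]. These methods handle table look-ups. The additional ingredient here is the treatment of the comparisons $y_u\le x_u$ by a random choice of $x$.

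A non-empty family of sets is *$\kappa$-spread* if every set $J$ is contained in at most a $\kappa^{-|J|}$ fraction of its members. We use the following result of Frankston, Kahn, Narayanan and Park [FKNP21, Theorems 1.1 and 1.6], which builds on [ALWZ21].

**Spread Lemma.** *There is a constant $c_0$ such that the following holds for every $\kappa$-spread family of sets of size at most $\ell$, where $\ell\ge2$. A random set containing each element independently with probability at least $c_0(\log\ell)/\kappa$ contains a member of the family with probability at least $1/2$.*

Taking the union of $j$ independent copies shows that element probabilities of at least $jc_0(\log\ell)/\kappa$ give failure probability at most $2^{-j}$.

Suppose now that $f$ has a monotone circuit of size $S$ with $2S\le m^{k/100}$. We call all its nodes gates. Put
$$t=2\log_q(2S)\le k^2/50,\qquad\eta=q^{-5k^3}.$$
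Densities refer to the uniform distributions on all address vectors and on all tables.

**Cleaning sets of address vectors.** The *weight* $\|I\|$ of a set $I$ of registers counts each switch once and each pointer $k$ times. A *piece with core $I$* is a non-empty set of address vectors that agree on $I$ and in which, for every set $J$ of other registers, any given addresses on $J$ occur in at most a $q^{-|J|/2}$ fraction of the members.

Let $A$ have density at least $1/(2S)$. Take a maximal $I$ such that some choice of addresses on $I$ is shared by at least a $q^{-\|I\|/2}$ fraction of $A$. By maximality, the vectors sharing it form a piece with core $I$. Its density lies between $q^{-\|I\|/2}/(2S)$ and $q^{-\|I\|}$, so $\|I\|\le t$.

To *clean* a set, we split off such pieces until the remainder has density below $1/(2S)$, and we discard the remainder. Each core contains at most $t$ registers, of which at most $t/k\le k/50$ are pointers.

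**Cleaning sets of tables.** A *cylinder* is the set of all tables with prescribed values in at most $2k^2$ entries. There are fewer than $q^{2k}$ pairs of an entry and a value, and so at most $q^{4k^3}$ cylinders.

To *clean* a set $B$, we discard $B\cap C$ whenever $C$ is a cylinder and $B\cap C$ is non-empty of density below $\eta$, until no such $C$ remains. Each cylinder is used at most once, so we lose density at most $q^{-k^3}\le1/(2S)$.

**Approximating the gates.** For a fixed $x$, we assign to each gate $R$ a set $A_R$ of address vectors and a set $B_R$ of tables. They are obtained by cleaning the following sets.

- For an input or constant: $\{r\mid R(\xi^{r,x})=1\}$ and $\{b\mid R(\zeta^b)=0\}$.
- For $R=R_1\lor R_2$: $A_{R_1}\cup A_{R_2}$ and $B_{R_1}\cap B_{R_2}$.
- For $R=R_1\land R_2$: $A_{R_1}\cap A_{R_2}$ and $B_{R_1}\cup B_{R_2}$.

In the last two cases, $A_R\times B_R$ is covered by $A_{R_1}\times B_{R_1}$ and $A_{R_2}\times B_{R_2}$. By Lemma 5.4, every address vector or table that is never discarded belongs to the corresponding set at the output gate. So both these sets have density at least $1/2$. For $r\in A_R$, let $I_R(r)$ be the core of the piece containing $r$.

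**Choosing $x$.** The sets $B_R$ do not depend on $x$, so we may choose $x$ after them.

The *path* of a leaf $v$ of $T$ is the set of its non-empty prefixes. Its *fringe* consists of the other nodes whose parent is a prefix of $v$.

A *test* consists of a leaf $v$, a set $J$ of at least $k/2$ nodes on its path, and a list of conditions on a table. Each condition has the form $b(g,\rho)=c$, or $\operatorname{sgn}(y_u-x_u)=c$ with $u\notin J$. A condition is *local* if it concerns $Q_u$ or $y_u$ for a node $u$ on the path or fringe of $v$. A test may have up to $3t/k$ arbitrary conditions and up to $2t$ further local ones.

There are fewer than $q^{2k}$ conditions, and fewer than $q^2$ local ones. So there are at most $(2p)^kq^{10t}=(2p)^k(2S)^{20}$ tests. We order $[m]^J$ lexicographically, with nodes nearer the root more significant.

**Lemma 5.5.** *There is an $x$ such that the following hold for every gate $R$.*

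1. *Let $C$ be a cylinder meeting $B_R$, and let $w$ be an inner node. For at least $p/8$ children $u$ of $w$, some table in $B_R\cap C$ has $y_u=x_u$.*
2. *If a table in $B_R$ passes a test and has $y|_J=x|_J$, then some table in $B_R$ passes the same test and has $y|_J>x|_J$.*

*Proof.* Choose $x$ uniformly at random.

For (1), the set $B_R\cap C$ has density at least $\eta$ and is contained in the product of its projections to single entries. So there are at most $\log(1/\eta)\le p/2$ children $u$ for which $y_u$ takes at most $m/2$ values on this set. Each other child has the required property with probability above $1/2$, independently. By Chernoff's bound, the failure probability is at most $e^{-p/32}$. There are $2^{O(k^3\log k)}$ triples $(R,C,w)$ and $p=k^6$, so (1) fails with probability $o(1)$.

For (2), the set of vectors $y|_J$ of the tables in $B_R$ that pass the test depends only on the values of $x$ outside $J$. So $x|_J$ is its maximum with probability at most $m^{-k/2}$. Since $2p\le m^{0.26}$, statement (2) fails with probability at most
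$$(2p)^k(2S)^{21}m^{-k/2}\le m^{-0.03k}=o(1).\qquad∎$$

**Descending through the circuit.** Fix such an $x$. Under a pair $(r,b)$, the *value* of a register $g$ is $b(g,r(g))$. We use the following terms, all relative to $(r,b)$.

- A non-root node $u$ is *open* if $Q_u$ has value 1 and $y_u\le x_u$. Otherwise it is *closed*.
- The pointer $P_w$ is *sound* if its value is an open child of $w$ or a closed prefix of $w$.
- The pair *follows* a leaf $v$ if every node $u$ on the path of $v$ is open with $y_u=x_u$, and every node in the fringe of $v$ is closed.

A gate $R$ is *good* if some $(r,b)\in A_R\times B_R$ follows a leaf and makes all pointers in $I_R(r)$ sound.

A constant is not good, since one of its sets is empty. The input for an exit $(w,\rho,u,s,\theta)$ is not good either. All its address vectors agree on $P_w$, so $P_w$ lies in every core. By the definition of $\xi^{r,x}$ and $\zeta^b$, every pair in its rectangle makes $P_w$ unsound.

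**Lemma 5.6.** *Let $R$ be a good gate or the output gate. Then there are $r'\in A_R$, distinct leaves $v_1,\dots,v_k$ and tables $b_1,\dots,b_k\in B_R$ such that each $(r',b_i)$ follows $v_i$ and makes every pointer except $P_{v_i}$ sound.*

*Proof.* Let $R$ be good, as witnessed by $(r,b)$ and a leaf $v$. Let $A$ be the piece containing $r$, and $I$ its core.

*Step 1: closing a node on the path.* Let $M$ be the set of values of the pointers in $I$ under $(r,b)$. Let $M^+$ consist of $M$ and the nodes on the path or fringe of $v$ whose switch is in $I$. Let $J$ be the set of nodes on the path that are not in $M$, so that $|J|\ge k/2$.

Consider the test that records the following facts about $b$:

- the entry $b(g,r(g))$, for each pointer $g\in I$ and each switch $g=Q_u\in I$ with $u\in M^+$;
- the sign of $y_u-x_u$, for each $u\in M^+\setminus J$.

Each pointer in $I$ accounts for at most three conditions, and each switch in $I$ for at most two further local ones. So this is indeed a test.

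By Lemma 5.5(2), some $b'\in B_R$ passes it and has $y'|_J>x|_J$. Let $u^*$ be the first node of $J$ at which $y'$ and $x$ differ, and let $w$ be its parent. Then $y'_{u^*}>x_{u^*}$. Every non-empty prefix $u$ of $w$ has $y'_u=x_u$: by the choice of $u^*$ if $u\in J$, and by the test otherwise.

Moreover, $P_w\notin I$. Otherwise $P_w$ would be sound under $(r,b)$. Its value would then be $u^*$, contrary to $u^*\notin M$.

*Step 2: growing new paths.* Let $C$ be the cylinder of tables that agree with $b'$ on the entries mentioned in the test, and on $y_u$ for all $u$ on the path of $v$.

We have $p/8>t+k+1$. So Lemma 5.5(1) provides a child $u\neq u^*$ of $w$ whose subtree carries no register of $I$, such that $C$ still meets $B_R$ after we add the requirement $y_u=x_u$. Add this requirement to $C$. Using the lemma again at each level, continue in the same way down to a leaf $v_1$.

Repeat this through $k-1$ further children of $w$ of the same kind to obtain $v_2,\dots,v_k$. At most $3t+k+k^2\le2k^2$ entries are ever fixed, so $C$ remains a cylinder. At the end, $B_R\cap C$ is non-empty and hence has density at least $\eta$.

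The $k$ chosen subtrees contain no node of $M^+$. Indeed, their switches are not in $I$, and a pointer with a target in such a subtree belongs either to $w$ or to a node of that subtree.

*Step 3: prescribing the other registers.* For each $i\in[k]$, we prescribe values for the registers outside $I$.

- A switch $Q_u$ with $u\in M$ keeps its value under $(r,b)$. Any other switch $Q_u$ gets 1 if $u$ is on the path of $v_i$, and 0 otherwise.
- The pointer of a proper prefix of $v_i$ gets the next node on the path of $v_i$. The pointer of a node that is not a prefix of $v_i$ gets the unique prefix of that node in the fringe of $v_i$. The pointer $P_{v_i}$ gets any value.

We claim that every pair in $A\times(B_R\cap C)$ that realises prescription $i$ follows $v_i$ and makes all pointers except $P_{v_i}$ sound.

The members of $A$ agree with $r$ on $I$. So the pointers in $I$ and the switches of the nodes in $M^+$ have the same values as under $(r,b)$. Each node in $M^+\setminus J$ is therefore open or closed as before. This includes all of $M$, so the pointers in $I$ remain sound.

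All nodes on the path of $v_i$ have $y_u=x_u$. Now let $u$ be on the path or fringe of $v_i$. It lies in a chosen subtree or on the path or fringe of $v$. If $u\notin M^+$, its switch is therefore outside $I$, and the prescription makes $u$ open or closed as required. If $u\in M^+$, there are three cases.

- If $u$ is a prefix of $w$, its switch still has value 1, so it is open.
- If $u=u^*$, then $y_u>x_u$, so it is closed.
- Otherwise $u$ is in the fringe of both $v$ and $v_i$, and it remains closed.

So the pair follows $v_i$. The prescription then makes all pointers outside $I$ sound, except for $P_{v_i}$. This proves the claim.

*Step 4: realising the prescriptions.* We need one $r'\in A$ that realises each of the $k$ prescriptions with some table in $B_R\cap C$. Suppose there is none. Then there are an index $i$ and a set $A'\subseteq A$ with $|A'|\ge|A|/k$ such that no pair in $A'\times(B_R\cap C)$ realises prescription $i$.

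View each $r'\in A'$ as the set $\{(g,r'(g))\mid g\notin I\}$. This family is $(p^2/k)$-spread, and its sets have size at most $4p^k$. In a uniformly random table, each entry $b(g,\rho)$ with $g\notin I$ has the prescribed value with probability at least $1/(2p)$, independently. For $j=\lceil\log(1/\eta)\rceil+1$,
$$\frac{jc_0\log(4p^k)}{p^2/k}=\frac{O(k^5\log^2k)}{p^2}\le\frac1{2p}.$$
By the Spread Lemma, the tables that realise the prescription with no member of $A'$ have density less than $\eta$. They include $B_R\cap C$, which is a contradiction.

*The output gate.* Here $A_R$ has density at least $1/2$, so it is itself a piece with empty core. We skip Step 1 and carry out the other steps with $A=A_R$ and $I=M=M^+=\varnothing$, starting with $w$ the root and $C$ the set of all tables. ∎

*Proof of Proposition 5.3.* Let $R$ be good or the output gate, and apply Lemma 5.6. The vector $r'$ has one core at $R$ and at most one at each predecessor of $R$. Together these cores contain at most $3k/50$ pointers. So we can choose $i$ such that $P_{v_i}$ is in none of them.

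The pair $(r',b_i)$ shows that $R$ is good. If $R$ has predecessors, then the pair lies in the rectangle of one of them, and that gate is good too. Starting from the output, we thus reach a good input or constant, which is impossible. ∎

This completes the proof of Theorem 5.1.

## 6. Conclusion

The Sum-of-Strategies Theorem depends only on the two laws (P1) and (P2), which are forced by games with three positions. Without absorption, all values still lie in the absorptive semiring $\top K$. This explains why semirings such as $\mathbb N^\infty$ satisfy the theorem but do not count strategies.

The closed form shows that, up to polynomial factors, the sum needs the same number of operations in every admissible semiring. For games with $n$ positions this number is $n^{\Theta(\log n/\log\log n)}$. Universal trees therefore do not give the smallest circuits, and polynomial-time algorithms for deciding the winner have no counterpart that uses only semiring operations.

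Our bounds match, up to the constant in the exponent, for $d\ge2^{(\log n)^\varepsilon}$. For fewer priorities the exponents differ by a factor of order $\log\log n/\log\log d$, and we leave the exact dependence on $d$ in that range open.
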